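\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{tm}{Theorem}[section]
\newtheorem{lem}[tm]{Lemma}
\newtheorem{cor}[tm]{Corollary}
\newtheorem{fact}[tm]{Fact}
\theoremstyle{definition}
\newtheorem{dfn}[tm]{Definition}
\newtheorem{rem}[tm]{Remark}

\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\OR}{\mathrm{OR}}
\newcommand{\crit}{\mathrm{crit}}
\newcommand{\lh}{\mathrm{lh}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\Ult}{\mathrm{Ult}}
\newcommand{\om}{\omega}
\newcommand{\sub}{\subseteq}
\newcommand{\rest}{\!\upharpoonright\!}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\Tame}{\mathcal{O}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\bS}{\boldsymbol{\Sigma}}
\newcommand{\bP}{\boldsymbol{\Pi}}

\begin{document}
\title{Shoenfield's theorem and uniformization under $I_0$}
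\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study definable choice for subsets of $V_{\lambda+1}$, assuming $\ZFC$ and that there is an elementary embedding
\[ j:L(V_{\lambda+1})\to L(V_{\lambda+1}) \]
with critical point below $\lambda$. We show that every $\bS^1_2$ subset of $V_{\lambda+1}$ is the projection of a tree on $\lambda^+$ which belongs to $L(V_{\lambda+1})$, and that the class $\bS^1_2$ has the scale and uniformization properties.

Shoenfield's tree does not give this, because at $\lambda$ its nodes are infinite sets of ordinals, and these cannot be wellordered in $L(V_{\lambda+1})$. We replace them with single ordinals, which witness the illfoundedness of one branch of an alternating chain. The extenders for the chain are obtained from the definability of $j\rest V_{\lambda+1}$ from $j\rest V_\lambda$.
\end{abstract}

\section{Introduction}

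A basic method of descriptive set theory is to represent a set of reals as the projection of a tree on the ordinals. Such a \emph{Suslin representation} gives each member of the set a canonical witness, its leftmost branch, and so allows one to make definable choices. Shoenfield showed that every $\bS^1_2$ set of reals is the projection of a definable tree on $\om\times\om_1$. Closely related is the theorem of Novikov and Kond\^o, which implies that every $\bS^1_2$ relation can be \emph{uniformized} by a $\bS^1_2$ function, that is, it contains such a function with the same domain. Under determinacy these results extend far up into $L(\mathbb R)$, and much of the theory of that model rests on them; see \cite{mosch}.

Woodin's axiom $I_0$ asserts that for some $\lambda$ there is an elementary
\[ j:L(V_{\lambda+1})\to L(V_{\lambda+1}) \]
with critical point below $\lambda$. It gives $L(V_{\lambda+1})$ a structure much like that of $L(\mathbb R)$ under determinacy. For example, in this model $\lambda^+$ is measurable and a coding lemma holds \cite{woodin}, and every subset of $V_{\lambda+1}$ has a perfect set property \cite{cramer_inverse}. See \cite{dimonte} for a survey.

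Suslin representations and uniformization have been missing from this analogy. Woodin introduced $\mathbb U(j)$-representations \cite{woodin}, which play the role of weakly homogeneous trees, and Cramer extended their theory and introduced $j$-Suslin representations \cite{cramer_implications}. But the witnesses in those representations range over sets which are not wellorderable in $L(V_{\lambda+1})$, so they provide no leftmost branches. Laver proved a form of $\bS^1_2$-absoluteness for Prikry extensions of the $\om$th iterate of $V$ (see \cite{laver} and \cite{dil}), but this concerns only the parameters lying in such a model. The recent monograph of Dimonte and Motto Ros \cite{dmr} develops the classical theory at cardinals such as $\lambda$, including uniformization theorems for Borel sets and boundedness theorems. As far as we know, it has been open whether, under $I_0$, even the coanalytic sets are Suslin, or can be uniformized, in $L(V_{\lambda+1})$.

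The obstacle is easy to describe. To witness that a linear order of $\lambda$ is wellfounded, Shoenfield's tree builds an order-preserving map into the ordinals in $\om$ steps. When $\lambda=\om$, each step labels finitely many points. When $\lambda$ is uncountable, the steps must label infinitely many points at once. So the nodes are infinite sets of ordinals, and not even ${}^\om\lambda$ is wellorderable in $L(V_{\lambda+1})$.\footnote{One can wellorder the nodes using the Axiom of Choice in $V$, but the resulting tree need not be definable or belong to $L(V_{\lambda+1})$.} We show that the classical theorems hold nonetheless.

\begin{tm}\label{tm:main}
Assume $\ZFC$ and that $I_0$ holds at $\lambda$. Then:
\begin{enumerate}
\item\label{item:suslin} Every $\bS^1_2$ subset of $V_{\lambda+1}$ is the projection of a tree on $V_\lambda\times\lambda^+$ which is definable from parameters over $H(\lambda^+)$, and so belongs to $L(V_{\lambda+1})$.
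\item\label{item:scale} Every $\bS^1_2$ subset of $V_{\lambda+1}$ admits a $\bS^1_2$-scale.
\item\label{item:unif} Every $\bS^1_2$ relation on $V_{\lambda+1}$, and in particular every $\bP^1_1$ relation, is uniformized by a $\bS^1_2$ function.
\end{enumerate}
\end{tm}

The proof appears in \S\ref{sec:scales}. It does not reach the higher projective levels, for which we leave the problem open.

Our starting point is an idea from Goldberg and Schlutzenberg's work on periodicity \cite{gs}. They show that an elementary embedding of an odd rank is definable from its restriction to the preceding rank, and they play such definitions against a least-counterexample argument which goes back to Suzuki \cite{suzuki}. At rank $\lambda+1$, definability lets us apply $j$ to statements about $j$ itself. In \S\ref{sec:tame} we deduce that any map $\lambda\to\lambda^+$ is a union of countably many small \emph{tame} pieces. Although $\lambda$ is singular, it behaves like a Woodin cardinal with respect to the sets which are ordinal definable from any one such piece.

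In \S\ref{sec:certify} we use this to build an iteration tree with two branches, copying the pieces from the odd branch to the even one. The odd branch is made illfounded. The even branch is then wellfounded, and so the order which was copied into it is a wellorder. The gain is that illfoundedness is witnessed by just one ordinal at each step.

Several ingredients are due to others. Alternating chains, the copying of types along them, and the use of a pair of indiscernible ordinals come from Martin and Steel's proof of projective determinacy \cite{ms_pd}; our use of types is modelled on Neeman's account \cite{neeman}. Witnessing illfoundedness by ordinals of ultrapowers goes back to Martin and Solovay \cite{martin_solovay}. What is new here is running that construction cofinally in a singular $\lambda$, so that it absorbs $\lambda$ many ordinals in $\om$ steps. Sections \ref{subsec:terminology} and \ref{sec:chains} contain background material.

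\subsection{Terminology, notation, basic facts}\label{subsec:terminology}

We work in $\ZFC$. Fix for the rest of the paper an elementary $j:L(V_{\lambda+1})\to L(V_{\lambda+1})$ with $\crit(j)<\lambda=j(\lambda)$. Write
\[ \LL=L(V_{\lambda+1}),\qquad H=H(\lambda^+),\qquad \kappa_0=\crit(j),\qquad\kappa_{n+1}=j(\kappa_n). \]
By Kunen's theorem, $\lambda=\sup_{n<\om}\kappa_n$. So $|V_\lambda|=\lambda$ and $V_\lambda\models\ZFC$. Each element of $H$ is coded by a subset of $V_\lambda$, so $H\in\LL$. Any wellorder of $V_\lambda$ belongs to $\LL$, so a tree on $V_\lambda\times\lambda^+$ is essentially a tree on ordinals. By $\ZFC^-$ we mean $\ZFC$ without Power Set, formulated with Collection and the wellordering principle.

Let $\Nn={}^\om V_\lambda$, with the product of the discrete topologies. The map $x\mapsto\langle x\cap V_{\kappa_n}\rangle_{n<\om}$ identifies $V_{\lambda+1}$ with a closed subset of $\Nn$, and we work with $\Nn$ from now on. For a tree $T$, $[T]$ is the set of its infinite branches. For $T$ on $V_\lambda\times Y$ and $x\in\Nn$, $T_x$ is the section of $T$ at $x$, and
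\[ p[T]=\{x\in\Nn: [T_x]\neq\emptyset\}. \]
A set is $\bS^1_1$ iff it is $p[T]$ for a tree $T$ on $V_\lambda\times V_\lambda$. The $\bP^1_n$ sets are the complements of the $\bS^1_n$ sets, and the $\bS^1_{n+1}$ sets are the projections along $\Nn$ of the $\bP^1_n$ sets. The same definitions apply to finite powers of $\Nn$. We use the following standard normal forms; see \cite{laver} and \cite{dmr}.

\begin{fact}\label{fact:normal_forms}
Let $B\sub\Nn$.
\begin{enumerate}
\item $B$ is $\bS^1_1$ iff there are a first-order formula $\varphi$ and $d\sub V_\lambda$ such that
\[ x\in B\iff\exists y\sub V_\lambda\ [(V_\lambda,\in,x,y,d)\models\varphi]. \]
\item $B$ is $\bS^1_2$ iff $B$ is $\Sigma_1$-definable from parameters over $H$.
\end{enumerate}
\end{fact}

A \emph{scale} on $B\sub\Nn$ is a sequence of maps $\varphi_n:B\to\OR$ with the following property. If $x_i\in B$ converge to $x$, and for each $n$ the values $\varphi_n(x_i)$ are eventually equal to some $\delta_n$, then $x\in B$ and $\varphi_n(x)\leq\delta_n$ for all $n$. It is a \emph{$\bS^1_2$-scale} iff the relation
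\[ x\in B\text{ and }[x'\notin B\text{ or }\varphi_n(x)\leq\varphi_n(x')] \]
of $(n,x,x')$ is $\bS^1_2$, and likewise with $<$ in place of $\leq$.

\section{The Martin--Steel Fact: Branches of alternating chains}\label{sec:chains}

Everything in this section is standard, or a routine variant of something standard.

\subsection{Alternating chains}

We write $i_E$ for the ultrapower map by an extender $E$.

\begin{dfn}
A short $(\kappa,\rho)$-extender $E$ is \emph{nice} iff $\rho$ is inaccessible, $\rho<i_E(\kappa)$, and $V_\rho\sub\Ult(V,E)$. We write $\crit(E)=\kappa$ and $\lh(E)=\rho$. Such an $E$ is \emph{strong for} a set $A$ iff
\[ i_E(A\cap V_\kappa)\cap V_\rho=A\cap V_\rho. \]
\end{dfn}

\begin{lem}\label{lem:copy}
Let $M,N$ be transitive models of $\ZFC$ with $V^M_{\kappa+1}=V^N_{\kappa+1}$. Suppose that in $M$, $E$ is a nice $(\kappa,\rho)$-extender which is strong for $A$. Let $i:N\to N'=\Ult(N,E)$ be the ultrapower map, with $N'$ transitive. Then $V^{N'}_\rho=V^M_\rho$, and for any $B\in N$ with $B\cap V_\kappa=A\cap V_\kappa$, we have $i(B)\cap V_\rho=A\cap V_\rho$.
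\end{lem}
\begin{proof}
The ultrapowers of $M$ and $N$ by $E$ use the same functions into $V_\kappa^M$. So they agree below rank $i(\kappa)$, and the two ultrapower maps agree on $V^M_{\kappa+1}$. Since $\rho<i(\kappa)$,
\[ i(B)\cap V_\rho=i(B\cap V_\kappa)\cap V_\rho=i^M_E(A\cap V_\kappa)\cap V_\rho=A\cap V_\rho.\qedhere \]
\end{proof}

\begin{dfn}\label{dfn:chain}
An \emph{alternating chain} is a finite or infinite sequence of extenders $E_0,E_1,\ldots$, with associated models $P_n,Q_n$, such that:
\begin{enumerate}[label=--]
\item $P_0=Q_0=V$;
\item $E_{2n}$ is a nice extender of $P_n$, and $Q_{n+1}=\Ult(Q_n,E_{2n})$;
\item $E_{2n+1}$ is a nice extender of $Q_{n+1}$, and $P_{n+1}=\Ult(P_n,E_{2n+1})$;
\item the lengths $\rho_n=\lh(E_n)$ are strictly increasing and below $\lambda$;
\item $\crit(E_n)<\rho_{n-1}$ for $n\geq1$, and $\rho_{n-2}<\crit(E_n)$ for $n\geq2$.
\end{enumerate}
We write $p_n:P_n\to P_{n+1}$ and $q_n:Q_n\to Q_{n+1}$ for the ultrapower maps, and $p_{mn},q_{mn}$ for their composites. For an infinite chain, $P_\infty$ and $Q_\infty$ are the two direct limits.
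\end{dfn}

In the usual numbering of the models, $P_\infty$ is the limit along the even branch and $Q_\infty$ the limit along the odd branch. By Lemma \ref{lem:copy}, $P_n$ and $Q_{n+1}$ agree below rank $\rho_{2n}$, and $Q_{n+1}$ and $P_{n+1}$ agree below rank $\rho_{2n+1}$. So the ultrapowers make sense. All the maps fix $\lambda$, since $\lambda$ is a strong limit cardinal of cofinality $\om$ and the extenders belong to $V_\lambda$.

\begin{fact}[Martin--Steel]\label{fact:ms}
The models $P_n,Q_n$ of an alternating chain are wellfounded, and we identify them with their transitive collapses. If the chain is infinite, then at least one of $P_\infty,Q_\infty$ is wellfounded.
\end{fact}

See \cite{ms_pd}, \cite{ms_trees} and \cite[\S2]{neeman}.\footnote{The second assertion is an instance of the branch existence theorem: an iteration tree of length $\om$, using nice extenders of increasing lengths, on a countable elementary submodel of a large $V_\theta$, has a cofinal branch whose limit embeds into $V_\theta$. Apply this to a hull containing the chain and descending sequences in both limits.}

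\subsection{Towers of measures}

A \emph{small measure of arity $n$} is a countably complete ultrafilter $U$ over $(V_\lambda)^n$ such that $(V_\beta)^n\in U$ for some $\beta<\lambda$. We identify $U$ with its restriction to the least such $(V_\beta)^n$, which is an element of $V_\lambda$. For $g:(V_\lambda)^n\to\OR$, $[g]_U$ is the ordinal represented by $g$ in $\Ult(V,U)$.

Suppose that $U'$ has arity $n+1$ and \emph{projects to} $U$, meaning that $\{s: s\rest n\in X\}\in U'$ for each $X\in U$. Then we have the order-preserving map
\[ \pi_{UU'}:\OR\to\OR,\qquad \pi_{UU'}([g]_U)=[s\mapsto g(s\rest n)]_{U'}. \]

\begin{dfn}
A \emph{tower} is a sequence $\langle U_n\rangle_{n<\om}$ such that $U_n$ is a small measure of arity $n$ and $U_{n+1}$ projects to $U_n$. A \emph{descent} for the tower is a sequence of ordinals $\langle\gamma_n\rangle_{n<\om}$ with $\gamma_{n+1}<\pi_{U_nU_{n+1}}(\gamma_n)$ for all $n$.
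\end{dfn}

\begin{lem}\label{lem:towers}
We have:
\begin{enumerate}
\item\label{item:local} Let $N$ be a transitive model of $\ZFC^-$ containing $V_\lambda$ and $\langle\kappa_n\rangle_{n<\om}$ as elements, and let $\theta\in N$ be an ordinal with $|\theta|^N\leq\lambda$. Then $N$ correctly computes $\pi_{UU'}\rest\theta$, uniformly in $U,U',\theta$.
\item\label{item:small_descent} If a tower has a descent, then it has one consisting of ordinals below $\lambda^+$.
\end{enumerate}
\end{lem}
\begin{proof}
Part \ref{item:local}: We may assume $\theta>0$. Let $h\in N$ map $\lambda$ onto $\theta$, and let $W$ be a small measure, concentrating on $D\in V_\lambda$. Any $g:D\to\theta$ has the form $h\circ g'$ with $g':D\to\lambda$. By countable completeness, there is $m$ such that $g'(s)<\kappa_m$ for $W$-almost all $s$. So $g$ agrees almost everywhere with $h\circ g''$ for some $g''\in V_\lambda$, and $h\circ g''\in N$.

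Hence $N$ correctly computes the ultrapower of $\theta$ by $W$, and this ultrapower has cardinality at most $\lambda$. Every ordinal below $\theta$ is $[g]_U$ for some $g$ with values in $\theta$. Taking $W=U$ and $W=U'$ gives the result.

Part \ref{item:small_descent}: Let $\langle[g_n]_{U_n}\rangle_{n<\om}$ be a descent. We may assume that each $g_n$ takes fewer than $\lambda$ values. Let $\sigma$ be the order isomorphism from the union of their ranges onto an ordinal $\theta<\lambda^+$. By \L o\'s's theorem, $\langle[\sigma\circ g_n]_{U_n}\rangle_{n<\om}$ is a descent. Its terms are below $\lambda^+$ by the previous paragraph, applied with $N=H$.
\end{proof}

\section{Tame labellings}\label{sec:tame}

\subsection{Applying $j$ to itself}

Let $k=j\rest V_\lambda$. Then $j\rest V_{\lambda+1}$ is the \emph{canonical extension}
\[ k^+(X)=\bigcup_{\alpha<\lambda}k(X\cap V_\alpha); \]
this is the first odd case of the periodicity theorem of \cite{gs}. If $x\in H$ is coded by a wellfounded relation $R\sub V_\lambda$, then $j(x)$ is coded by $k^+(R)$. So $j\rest H$ is definable over $H$ from $k$, and in particular $j\rest H\in\LL$. We can therefore define
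\[ j_0=j\rest H,\qquad j_{m+1}=j(j_m). \]
By elementarity, each $j_m:H\to H$ is elementary with critical point $\kappa_m$, and $j_m(\kappa_n)=\kappa_{n+1}$ for $n\geq m$. Also $j_m$ is defined from $j_m\rest V_\lambda$ just as $j_0$ is defined from $k$. Since $\langle j_m\rest V_\lambda\rangle_{m<\om}\in H$, it follows that $\langle j_m\rangle_{m<\om}\in\LL$.

The first two parts of the next lemma are versions of the stability results in \cite[\S5]{gs}.

\begin{lem}\label{lem:iterates}
We have:
\begin{enumerate}
\item\label{item:stable} If $x\in H$ and $j_m(x)=x$, then $j_{m+1}(x)=x$.
\item\label{item:eventually} For each $\alpha<\lambda^+$ there is $m$ such that $j_m(\alpha)=\alpha$.
\item\label{item:commute} If $F:H\to H$ is definable over $\LL$ from $\lambda$, then $j_m\circ F=F\circ j_m$ for all $m$.
\end{enumerate}
\end{lem}
\begin{proof}
Part \ref{item:stable}: If $j_0(x)=x$, then $j_1(x)=j(j_0)(j(x))=j(j_0(x))=x$. So $\LL$ satisfies that each fixed point of $j_0$ is fixed by $j_1$. Apply $j$ to this statement $m$ times.

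Part \ref{item:eventually}: Otherwise let $\alpha<\lambda^+$ be least such that every $j_m$ moves $\alpha$. Then $j(\alpha)$ is the least ordinal moved by every $j_{m+1}$. By part \ref{item:stable} this is $\alpha$ again. So $j_0(\alpha)=\alpha$, a contradiction.

Part \ref{item:commute}: As $j(F)=F$, we have $j_0\circ F=F\circ j_0$. This is a statement in $\LL$ about the sets $j_0$ and $F$, so we can again apply $j$ to it $m$ times.
\end{proof}

\subsection{Reflection}

\begin{dfn}
Let $A\sub V_\lambda$ and $\kappa<\lambda$. Say that $\kappa$ \emph{reflects} $A$ iff for each $\beta<\lambda$ there is a nice extender $E$ with $\crit(E)=\kappa$ and $\beta<\lh(E)<\lambda$ which is strong for $A$.
\end{dfn}

This is a first-order property over $(V_\lambda,\in,A)$, so it is absolute between $V$ and $\LL$.

\begin{lem}\label{lem:reflect}
If $A\sub V_\lambda$ and $j_m(A)=A$, then $\kappa_n$ reflects $A$ for all $n\geq m$.
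\end{lem}
\begin{proof}
By Lemma \ref{lem:iterates}, $j_n(A)=A$. Given $\beta<\lambda$, let $\rho$ be the least inaccessible above $\max(\beta,\kappa_n)$. Let $\ell$ be a composite $j_n\circ\cdots\circ j_n$ with $\ell(\kappa_n)>\rho$, and let $E$ be the $(\kappa_n,\rho)$-extender derived from $\ell$. Then $V_\rho\sub\Ult(V,E)$, and the factor map from $\Ult(V_\lambda,E)$ to $V_\lambda$ is the identity on $V_\rho$. So $\rho\leq i_E(\kappa_n)$. The inequality is strict, because $i_E(\kappa_n)$ is a limit of inaccessibles in the ultrapower and $\rho$ is not. Finally,
\[ i_E(A\cap V_{\kappa_n})\cap V_\rho=\ell(A\cap V_{\kappa_n})\cap V_\rho=A\cap V_\rho.\qedhere \]
\end{proof}

Not every $A\sub V_\lambda$ is reflected by unboundedly many cardinals; consider a cofinal subset of $\lambda$ of ordertype $\om$. So we have to restrict attention to certain parameters.

\begin{dfn}
A \emph{labelling} is an injective function $z$ from a bounded subset of $\lambda$ into $\lambda^+$. It induces the wellorder $<_z$ of $\dom(z)$ given by $\xi<_z\xi'$ iff $z(\xi)<z(\xi')$.

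A labelling $z$ is \emph{tame} iff every $A\sub V_\lambda$ which is ordinal definable from $z$ in $\LL$ is reflected by unboundedly many $\kappa<\lambda$. We write $\Tame$ for the set of tame labellings.
\end{dfn}

Note that $\Tame$ is definable over $\LL$ from $\lambda$.

\begin{tm}\label{tm:tame}
Every injection $f:\lambda\to\lambda^+$ is the union of an increasing sequence $\emptyset=z_0\sub z_1\sub\cdots$ of tame labellings.
\end{tm}
\begin{proof}
We first show that a labelling $z$ which is fixed by some $j_m$ is tame. For $x\in H$, let $F(x)$ be the first set $A\sub V_\lambda$, in the canonical wellorder of the sets ordinal definable from $x$ in $\LL$, which is not reflected by unboundedly many $\kappa<\lambda$. Put $F(x)=\emptyset$ if there is no such set. By Lemma \ref{lem:iterates}(\ref{item:commute}),
\[ j_m(F(z))=F(j_m(z))=F(z). \]
So by Lemma \ref{lem:reflect}, $F(z)$ is reflected by unboundedly many $\kappa<\lambda$. Hence $z$ has no counterexample to tameness.

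Now let $z_0=\emptyset$, and let $z_{m+1}$ be the restriction of $f$ to
\[ \{\xi<\kappa_m: j_{m+1}(f(\xi))=f(\xi)\}. \]
Then $z_{m+1}$ has size less than $\crit(j_{m+1})$ and its elements are fixed by $j_{m+1}$. So it is fixed by $j_{m+1}$, and is tame. By Lemma \ref{lem:iterates}(\ref{item:stable}) and (\ref{item:eventually}), the sequence is increasing with union $f$.
\end{proof}

\section{Certifying wellorders by single ordinals}\label{sec:certify}

In this section we prove the following theorem, from which Theorem \ref{tm:main} will follow by classical arguments.

\begin{tm}\label{tm:certify}
There is a tree $\Cc$ on $V_\lambda$, together with an assignment to each $r\in\Cc$ of
\begin{enumerate}[label=--]
\item a linear order $<_r$ of a bounded subset of $\lambda$, and
\item a small measure $U_r$ whose arity is the length of $r$,
\end{enumerate}
with the following properties. For each $c\in[\Cc]$, each $<_{c\restriction n}$ is a suborder of $<_{c\restriction(n+1)}$, and $\langle U_{c\restriction n}\rangle_{n<\om}$ is a tower. Let $<_c$ be the union of these orders, and call $c$ \emph{certified} iff its tower has a descent. Then:
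\begin{enumerate}
\item\label{item:sound} If $c$ is certified then $<_c$ is a wellorder.
\item\label{item:complete} For each $\alpha<\lambda^+$ there is a certified $c$ such that $<_c$ has ordertype at least $\alpha$.
\end{enumerate}
\end{tm}

The tree and the assignments will be defined in $V$, using a wellorder which does not belong to $\LL$. This does no harm: they are subsets of $V_\lambda$, so they belong to $\LL$ however they are defined.

\subsection{Types}

An \emph{index} is a limit ordinal above $\lambda^+$. For an index $\gamma$ and $z\in\Tame$, the \emph{type} of $z$ at $\gamma$ is
\[ t_\gamma(z)=\{(\varphi,a)\in\om\times V_\lambda: V_\gamma^{\LL}\models\varphi(z,a,\lambda,\Tame)\}, \]
where formulas are identified with integers. We will use two properties of types.

First, $t_\gamma(z)$ is ordinal definable from $z$ in $\LL$. Since $z$ is tame, it is reflected by unboundedly many $\kappa<\lambda$.

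Second, if $\eta<\gamma$ are indices, then $V_\gamma^{\LL}$ correctly recognizes that $\eta$ is an index, computes the function $z\mapsto t_\eta(z)$, and determines which cardinals reflect $t_\eta(z)$. This is uniform in $\eta$ and $\gamma$, using the parameters $\lambda$ and $\Tame$. So statements about these things can occur in $t_\gamma$.

As $\gamma$ varies, the function $z\mapsto t_\gamma(z)$ ranges over a set. So we can fix indices $\nu,\nu'$ with
\begin{equation}\label{eqn:indisc}
\nu+\om<\nu'\qquad\text{and}\qquad t_\nu(z)=t_{\nu'}(z)\text{ for all }z\in\Tame.
\end{equation}
Fix also a wellorder $\lhd$ of $\Tame$.

All of this is first-order over $V$ in the parameters $\lambda,\nu,\nu',\lhd$. So it transfers to the models of an alternating chain. A superscript indicates the model in which a notion is computed. Given a chain, we write $\nu_n=p_{0n}(\nu)$ and $\nu'_n=p_{0n}(\nu')$.

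\subsection{Runs}

\begin{dfn}\label{dfn:run}
A \emph{run} of length $n$ is a sequence
\[ r=\langle(E_{2i},E_{2i+1},\mu_{i+1},u_{i+1},a_{i+1})\rangle_{i<n} \]
of elements of $V_\lambda$ satisfying the following conditions.
\begin{enumerate}
\item $\langle E_i\rangle_{i<2n}$ is an alternating chain, and $a_{i+1}\in V_\lambda^{Q_{i+1}}$ for $i<n$.
\item\label{item:w} The following recursion produces labellings $w_i\in\Tame^{P_i}$ for all $i\leq n$. Put $w_0=\emptyset$. Let $w_{i+1}$ be the $p_{0,i+1}(\lhd)$-least $w\in\Tame^{P_{i+1}}$ such that $p_i(w_i)\sub w$ and
\[ P_{i+1}\models\text{``}\mu_{i+1}\text{ reflects }t_{\nu_{i+1}}(w)\text{, and }t_{\nu_{i+1}}(w)\cap V_{\mu_{i+1}}=u_{i+1}\text{''}. \]
\item\label{item:dom} $\dom(w_i)\sub\crit(E_{2i+1})$ for $i<n$.
\end{enumerate}
Let $\Cc$ be the tree of runs. For $r$ as above, let $<_r$ be $<_{w_n}$. Let $s_n=\langle q_{in}(a_i)\rangle_{1\leq i\leq n}$, and let
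\[ U_r=\{X\sub(V_\lambda)^n: s_n\in q_{0n}(X)\}. \]
\end{dfn}

The sequence $s_n$ has rank below $\lambda$, so $U_r$ is a small measure. Since $s_{n+1}\rest n=q_n(s_n)$, the measures along a branch $c\in[\Cc]$ form a tower. Writing $U_n=U_{c\restriction n}$, we have order-preserving factor maps
\[ e_n:\OR\to\OR,\qquad e_n([g]_{U_n})=q_{0n}(g)(s_n), \]
and these satisfy
\begin{equation}\label{eqn:commute}
e_{n+1}\circ\pi_{U_nU_{n+1}}=q_n\circ e_n.
\end{equation}
By conditions \ref{item:w} and \ref{item:dom}, for $\xi\in\dom(w_n)$ we have $p_n(\xi)=\xi$ and
\begin{equation}\label{eqn:cohere}
w_{n+1}(\xi)=p_n(w_n(\xi)).
\end{equation}
In particular, $<_{c\restriction n}$ is a suborder of $<_{c\restriction(n+1)}$.

\begin{proof}[Proof of Theorem \ref{tm:certify}(\ref{item:sound})]
Let $\langle\gamma_n\rangle_{n<\om}$ be a descent for the tower of $c$. By line (\ref{eqn:commute}), $e_{n+1}(\gamma_{n+1})<q_n(e_n(\gamma_n))$ for all $n$. So $Q_\infty$ is illfounded. By Fact \ref{fact:ms}, $P_\infty$ is wellfounded.

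For $\xi$ in the field of $<_c$, take $n$ with $\xi\in\dom(w_n)$, and send $\xi$ to the image of $w_n(\xi)$ in $P_\infty$. By line (\ref{eqn:cohere}), this is independent of $n$. It embeds $<_c$ into the ordinals of $P_\infty$, so $<_c$ is a wellorder.
\end{proof}

\subsection{Every wellorder embeds into a certified one}

\begin{proof}[Proof of Theorem \ref{tm:certify}(\ref{item:complete})]
We may assume $\alpha\geq\lambda$. Fix a bijection $f:\lambda\to\alpha$, and write $f=\bigcup_{n<\om}z_n$ as in Theorem \ref{tm:tame}.

We construct an infinite alternating chain, together with $\mu_n$, $u_n$ and an index $\gamma_n$ of $Q_n$, for each $n$. The labellings $w_n$ will be those of Definition \ref{dfn:run}. Write $z_n^*=q_{0n}(z_n)$, so $z_n^*\in\Tame^{Q_n}$. We maintain the following conditions:
\begin{enumerate}[label=(\alph*)]
\item\label{inv:agree} $V^{P_n}_{\mu_n+1}=V^{Q_n}_{\mu_n+1}$, and if $n>0$ then $\rho_{2n-2}<\mu_n<\rho_{2n-1}$;
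\item\label{inv:types} $t^{P_n}_{\nu_n}(w_n)\cap V_{\mu_n}=u_n=t^{Q_n}_{\gamma_n}(z_n^*)\cap V_{\mu_n}$;
\item\label{inv:reflect} $P_n\models$ ``$\mu_n$ reflects $t_{\nu_n}(w_n)$'';
\item\label{inv:dom} $\dom(z_n^*)$ is a bounded subset of $\mu_n$;
\item\label{inv:descend} if $n>0$ then $\gamma_n<q_{n-1}(\gamma_{n-1})$.
\end{enumerate}
The types record a bound on the domain, membership in the domain, and the induced order. So \ref{inv:types} and \ref{inv:dom} imply that
\begin{equation}\label{eqn:same_order}
\dom(w_n)=\dom(z_n^*)\qquad\text{and}\qquad {<_{w_n}}={<_{z^*_n}}.
\end{equation}

To start, $w_0=z_0=\emptyset$. Let $\gamma_0=\nu$, let $\mu_0$ be a cardinal reflecting $t_\nu(\emptyset)$, and let $u_0=t_\nu(\emptyset)\cap V_{\mu_0}$. Now suppose we have reached stage $n$.

\medskip
\noindent\emph{Step 1: Choosing $E_{2n}$ and $\gamma_{n+1}$.}
Work in $P_n$. As $w_n$ is tame, there is $\sigma<\lambda$ which reflects $t_{\nu_n+\om}(w_n)$, with $\sigma>\mu_n$, and with $\sigma>\rho_{2n-1}$ if $n>0$. Let
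\[ v=t_{\nu_n+\om}(w_n)\cap V_\sigma. \]
By line (\ref{eqn:indisc}), $t_{\nu_n}(w_n)=t_{\nu'_n}(w_n)$. So by \ref{inv:reflect} there is a nice $E_{2n}$, with critical point $\mu_n$ and length $\rho_{2n}\in(\sigma,\lambda)$, which is strong for $t_{\nu'_n}(w_n)$.

Form $Q_{n+1}=\Ult(Q_n,E_{2n})$, and write $\bar z=q_n(z_n^*)$. By \ref{inv:agree}, \ref{inv:types} and Lemma \ref{lem:copy},
\begin{equation}\label{eqn:step1}
t^{Q_{n+1}}_{q_n(\gamma_n)}(\bar z)\cap V_{\rho_{2n}}=t^{P_n}_{\nu'_n}(w_n)\cap V_{\rho_{2n}}.
\end{equation}
Consider the following statement about a labelling $z$, in the parameter $(\sigma,v)\in V_{\rho_{2n}}$:
\begin{quote}
``There is an index $\eta$ such that $\eta+\om$ exists, $\sigma$ reflects $t_{\eta+\om}(z)$, and $t_{\eta+\om}(z)\cap V_\sigma=v$.''
\end{quote}
It belongs to the right side of (\ref{eqn:step1}), as witnessed by $\eta=\nu_n$. So it belongs to the left side. We therefore get an index $\gamma_{n+1}$ of $Q_{n+1}$ such that $\gamma_{n+1}+\om<q_n(\gamma_n)$ and
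\begin{equation}\label{eqn:sigma}
Q_{n+1}\models\text{``}\sigma\text{ reflects }t_{\gamma_{n+1}+\om}(\bar z)\text{, and }t_{\gamma_{n+1}+\om}(\bar z)\cap V_\sigma=v\text{''}.
\end{equation}

\medskip
\noindent\emph{Step 2: Choosing $E_{2n+1}$ and copying the next piece.}
Work in $Q_{n+1}$. The labelling $z^*_{n+1}$ is tame and extends $\bar z$. So there is $\mu_{n+1}<\lambda$, above both $\rho_{2n}$ and $\sup\dom(z^*_{n+1})$, which reflects $t_{\gamma_{n+1}}(z^*_{n+1})$. Let
\[ u_{n+1}=t_{\gamma_{n+1}}(z^*_{n+1})\cap V_{\mu_{n+1}}. \]
By line (\ref{eqn:sigma}) there is a nice $E_{2n+1}$, with critical point $\sigma$ and length $\rho_{2n+1}\in(\mu_{n+1},\lambda)$, which is strong for $t_{\gamma_{n+1}+\om}(\bar z)$.

The models $P_n$ and $Q_{n+1}$ agree below rank $\rho_{2n}>\sigma$, so we can form $P_{n+1}=\Ult(P_n,E_{2n+1})$. By the definition of $v$, line (\ref{eqn:sigma}) and Lemma \ref{lem:copy},
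\begin{equation}\label{eqn:step2}
t^{P_{n+1}}_{\nu_{n+1}+\om}(p_n(w_n))\cap V_{\rho_{2n+1}}=t^{Q_{n+1}}_{\gamma_{n+1}+\om}(\bar z)\cap V_{\rho_{2n+1}}.
\end{equation}
Now consider the following statement about $z$, in the parameter $(\mu_{n+1},u_{n+1})\in V_{\rho_{2n+1}}$:
\begin{quote}
``Letting $\eta$ be the largest limit ordinal, there is $z'\in\Tame$ such that $z\sub z'$, $\mu_{n+1}$ reflects $t_\eta(z')$, and $t_\eta(z')\cap V_{\mu_{n+1}}=u_{n+1}$.''
\end{quote}
It belongs to the right side of (\ref{eqn:step2}), as witnessed by $z^*_{n+1}$. So it belongs to the left side, where $\eta$ denotes $\nu_{n+1}$. This says exactly that the labelling $w_{n+1}$ of Definition \ref{dfn:run} exists.

Conditions \ref{inv:agree}--\ref{inv:descend} now hold at $n+1$. The critical points and lengths satisfy Definition \ref{dfn:chain}, and $\dom(w_n)\sub\mu_n<\sigma=\crit(E_{2n+1})$. This completes the recursion.

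\medskip
\noindent\emph{The descent.}
By induction on $n$, every element of $Q_n$ has the form $q_{0n}(g)(a)$, where $g\in V$ is a function on $V_\lambda$ and $a\in V_\lambda^{Q_n}$. For $n\geq1$, choose $a_n$ so that $\gamma_n$ has this form with $a=a_n$. Then
\[ c=\langle(E_{2n},E_{2n+1},\mu_{n+1},u_{n+1},a_{n+1})\rangle_{n<\om} \]
is a branch of $\Cc$, and for each $n$ we have $\gamma_n=e_n(\bar\gamma_n)$ for some ordinal $\bar\gamma_n$. By \ref{inv:descend} and line (\ref{eqn:commute}),
\[ e_{n+1}(\bar\gamma_{n+1})<q_n(e_n(\bar\gamma_n))=e_{n+1}(\pi_{U_nU_{n+1}}(\bar\gamma_n)). \]
So $\langle\bar\gamma_n\rangle_{n<\om}$ is a descent, and $c$ is certified.

\medskip
\noindent\emph{The ordertype.}
For $\xi<\lambda$, take $n$ with $\xi\in\dom(z_n)$, and let $h(\xi)=q_{0n}(\xi)$. By \ref{inv:dom}, $h(\xi)<\mu_n=\crit(q_n)$, so $h(\xi)$ does not depend on $n$. For $\xi,\xi'\in\dom(z_n)$, elementarity and line (\ref{eqn:same_order}) give
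\[ f(\xi)<f(\xi')\iff h(\xi)<_{z^*_n}h(\xi')\iff h(\xi)<_ch(\xi'). \]
So $h\circ f^{-1}$ embeds $\alpha$ into $<_c$.
\end{proof}

\section{Scales and uniformization}\label{sec:scales}

Fix $d\sub V_\lambda$ coding $\langle\kappa_n\rangle_{n<\om}$, a wellorder of $V_\lambda$, the tree $\Cc$, and the assignments $r\mapsto{<_r}$ and $r\mapsto U_r$.

Let $S^*$ be the tree on $V_\lambda\times\lambda^+$ consisting of all pairs $(r,\langle\gamma_i\rangle_{i<n})$ such that $r\in\Cc$ has length $n$ and
\[ \gamma_{i+1}<\pi_{U_{r\restriction i}U_{r\restriction(i+1)}}(\gamma_i)\qquad\text{whenever }i+1<n. \]
By Lemma \ref{lem:towers}(\ref{item:small_descent}), $p[S^*]$ is the set of certified branches of $\Cc$.

For a tree $S$ with one coordinate in $\lambda^+$, let $S|\theta$ be the subtree in which that coordinate is restricted to $\theta$. For $d'\sub V_\lambda$, call $(N,\theta)$ \emph{$d'$-suitable} iff $N\in H$ is a transitive model of $\ZFC^-$ with $V_\lambda,d,d'\in N$, and $\theta\in N$ is an ordinal with $|\theta|^N\leq\lambda$. Call $S$ \emph{local} iff there are $d'$ and a formula which, for every $d'$-suitable $(N,\theta)$, defines $S|\theta$ over $N$ from $V_\lambda,d,d',\theta$.

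By taking elementary submodels of $H$ of size $\lambda$, for each $\theta<\lambda^+$ there are $d'$-suitable pairs $(N,\theta)$ with $N$ containing any given element of $H$. So local trees are definable from parameters over $H$. By Lemma \ref{lem:towers}(\ref{item:local}), $S^*$ is local.

\begin{proof}[Proof of Theorem \ref{tm:main}]
Part \ref{item:suslin}: Let $B\sub\Nn$ be $\bS^1_2$. We show that $B=p[S]$ for a local tree $S$. Fix a tree $T$ on $(V_\lambda)^3$ such that
\[ x\in B\iff\exists y\ [T_{x,y}\text{ is wellfounded}]. \]
Let $R(x,c)$ assert that $c\in[\Cc]$ and that there are $y\in\Nn$ and a map $g$ from $T_{x,y}$ into the field of $<_c$ such that $g(s')<_cg(s)$ whenever $s'$ properly extends $s$. Then
\begin{equation}\label{eqn:B}
x\in B\iff\exists c\in p[S^*]\ R(x,c).
\end{equation}
Indeed, the implication from right to left follows from Theorem \ref{tm:certify}(\ref{item:sound}). Conversely, a wellfounded tree on $V_\lambda$ has rank below $\lambda^+$, so the other implication follows from Theorem \ref{tm:certify}(\ref{item:complete}).

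By Fact \ref{fact:normal_forms}, $R$ is $\bS^1_1$. So there is a tree $T'$ on $(V_\lambda)^3$ such that $R(x,c)$ holds iff $T'_{x,c}$ has a branch. Let $S$ consist of the quadruples $(s,r,u,\vec\gamma)$ with $(s,r,u)\in T'$ and $(r,\vec\gamma)\in S^*$. Then $S$ is local, with parameter $d'=T'$, and $B=p[S]$ by line (\ref{eqn:B}). As $|V_\lambda|=\lambda$, the last three coordinates can be coded by a single ordinal below $\lambda^+$.

Part \ref{item:scale}: Keep $S$ in its uncoded form. Use the wellorder of $V_\lambda$ coded by $d$ to wellorder $(V_\lambda)^2\times\lambda^+$ lexicographically. A branch of $S_x$ involves only countably many ordinals. So for $x\in B$ there is a least $\theta(x)<\lambda^+$ such that $(S|\theta(x))_x$ has a branch. Let $b_x$ be its leftmost branch. Let $\varphi_n(x)$ be the rank of the pair
\[ (\theta(x),b_x\rest n) \]
in the lexicographic order.

Suppose that $x_i\in B$ converge to $x$ and that each $\varphi_n(x_i)$ is eventually constant. Then $\theta(x_i)$ is eventually equal to some $\theta$, and the $b_{x_i}$ converge to a branch $b$ of $(S|\theta)_x$. So $x\in B$ and $\theta(x)\leq\theta$. If $\theta(x)=\theta$, then $b_x$ is lexicographically at most $b$. Thus $\langle\varphi_n\rangle_{n<\om}$ is a scale.

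Now let $(N,\theta)$ be $d'$-suitable, with $x,x'\in N$. In $N$, every tree on a wellordered set has either a branch or a rank function. So for each $\theta'\leq\theta$, $N$ correctly decides whether $(S|\theta')_x$ and $(S|\theta')_{x'}$ have branches, and correctly computes their leftmost branches. Therefore, if $x\in B$ and $\theta(x)\leq\theta$, then $N$ computes $\theta(x)$ and $b_x$. It also decides whether $x'\in B$ with $\theta(x')\leq\theta(x)$, and if so it computes $\theta(x')$ and $b_{x'}$. This is enough to decide both comparison relations of the scale at $(n,x,x')$. So each relation holds iff some $d'$-suitable $(N,\theta)$ verifies it. This is a $\Sigma_1$ condition over $H$, so by Fact \ref{fact:normal_forms} we have a $\bS^1_2$-scale.

Part \ref{item:unif}: Let $B\sub\Nn^2$ be $\bS^1_2$. The proof of part \ref{item:suslin} gives a local tree $S$ with $B=p[S]$, now with two coordinates for $(x,y)$. Regard $y$ as part of the witness, so that $S$ projects to $\dom(B)$. Define $\theta(x)$ and $b_x$ for this tree as above, and let $F(x)$ be the $y$-coordinate of $b_x$. Then $F$ uniformizes $B$. Moreover, $F(x)=y$ iff some $d'$-suitable $(N,\theta)$ with $x,y\in N$ computes that $\theta(x)\leq\theta$ and that $y$ is this coordinate of $b_x$. So $F$ is $\bS^1_2$.
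\end{proof}

We also obtain a form of Shoenfield's absoluteness theorem which applies to all parameters at once.

\begin{cor}\label{cor:absolute}
For each $\bS^1_2$ relation $B\sub\Nn^2$ there is a tree $S\in L(V_{\lambda+1})$ on $(V_\lambda)^2\times\lambda^+$ with the following property. If $M$ is a transitive model of $\ZFC$ containing $S$, and $x\in M\cap\dom(B)$, then there is $y\in M$ with $(x,y)\in B$.
\end{cor}
\begin{proof}
Take $S$ with $B=p[S]$. Then $S_x$ is illfounded, so it has a branch in $M$.
\end{proof}

\begin{rem}
Shoenfield's tree belongs to $L$. In contrast, the tree of Corollary \ref{cor:absolute} for a universal $\bS^1_2$ relation does not belong to $L[x]$ for any $x\sub V_\lambda$. For we may assume that $x$ codes $V_\lambda$ and the parameters involved. Since $\lambda^+$ is measurable in $\LL$ \cite{woodin}, $x^\#$ exists. The relation ``$y$ codes $x^\#$'' is $\Sigma_1$ over $H$, as it is enough to check the wellfoundedness of the model generated by $\om_1$ indiscernibles. So if $S\in L[x]$, then $x^\#\in L[x]$, which is impossible.
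\end{rem}

\section{Questions and related work}

The main question left open is whether, under $I_0$, every $\bP^1_2$ subset of $V_{\lambda+1}$ is Suslin in $L(V_{\lambda+1})$, and whether every projective relation can be uniformized there. The certificates used in this paper cannot suffice for that. Having a descent is a $\bS^1_2$ property of a tower of small measures, so any set represented as in line (\ref{eqn:B}) is $\bS^1_2$. It seems natural to try instead ultrapowers by measures which do not belong to $V_\lambda$, such as those appearing in $\mathbb U(j)$-representations.

We also do not know whether the uniformizing function for a $\bP^1_1$ relation can be taken to be $\bP^1_1$, as in the Novikov--Kond\^o theorem. Our construction gives no useful bound on $\theta(x)$ in terms of the rank of the wellorder being certified.

Finally, $I_0$ was used to produce the chain only through Theorem \ref{tm:tame}. Laver \cite{laver} and Dimonte, Iannella and L\"ucke \cite{dil} obtain information about $\bS^1_2$ sets from the weaker axiom $I_2$. Does $I_2$, or $I_1$, already imply that $\bS^1_2$ has the uniformization property?

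\end{document}
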